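\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mtt}{\mathtt}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\Lex}{L^{\rm ex}}
\newcommand{\LG}{L^{\rm G}}

\title[From Glauber--Kawasaki dynamics to $\Phi^4_2$]
{Critical fluctuations of Glauber--Kawasaki dynamics\\ in dimension two: convergence to $\Phi^4_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider spins on the discrete torus $\bb T^2_n$ which are stirred at rate $n^2$ and flipped at rate $n$. The flip rates have finite range and are not assumed to be reversible. They are tuned to within $O(\log n/n)$ of a pitchfork bifurcation. We prove that, starting out of equilibrium, the magnetization field normalized by $n^{-3/2}$ converges in the Skorohod topology to the solution of the dynamical $\Phi^4_2$ equation. If the reaction term has no other zero, the stationary states converge to the $\Phi^4_2$ measure.
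\end{abstract}

\maketitle

\section{Introduction}

Consider spins $\sigma_x=\pm1$ on the discrete torus $\bb T^d_n$. Neighbouring spins are exchanged at rate $n^2$, and each spin flips at a slower rate which depends on the spins nearby. This is the Glauber--Kawasaki, or reaction-diffusion, dynamics of De Masi, Ferrari and Lebowitz \cite{DFL}. When the flip rates are of order one, the magnetization follows an equation $\partial_tu=\Delta u+\mtt p(u)$. Its fluctuations have size $n^{-d/2}$ and solve the linearized equation with a Gaussian noise.

Linear equations are the usual outcome of fluctuation theory. They are derived through the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}. This principle was carried out of equilibrium by Chang and Yau \cite{CY} in $d=1$, and in $d\le3$ by Jara and Menezes \cite{JM} and by Landim and Sethuraman \cite{LS}. The last article names as a major open direction the derivation of \emph{non-linear} stochastic partial differential equations from microscopic dynamics, beyond the one-dimensional Burgers and KPZ equations \cite{BG,GJ}.

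The natural place to look for such an equation is a critical point, where $\mtt p(u)\approx-\lambda u^3$. For Ising models with Kac interactions, whose range diverges with the system, the Glauber dynamics converges there to the $\Phi^4_d$ equation. This is due to \cite{BPRS,FR} in $d=1$, to Mourrat and Weber \cite{MW1} in $d=2$, and to Grazieschi, Matetski and Weber \cite{GMW} in $d=3$; see \cite{Z} for a conservative analogue in $d=1$. Less is known for interactions of fixed range. Jara and Landim \cite{JL} accelerated a voter perturbation of the stirring dynamics and obtained the linear stochastic heat equation. For the critical Glauber--Kawasaki dynamics in $d=1$, Dagallier and Landim \cite{DL} showed that the total magnetization solves a non-linear stochastic ordinary differential equation. Cardoso, Landim and Tsunoda \cite{CLT} found its non-Gaussian stationary law.

The difficulty is the following. In a Kac model the drift is already a function of a coarse-grained field. Here it is an average of local functions of order one, and it has to be identified with an error $o(n^{-3/2})$ per site. At this precision local equilibrium is not accurate enough. The flips create correlations of order $1/n$ between neighbouring spins, and these change the limit. Moreover, the invariant measure is in general unknown.

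The purpose of this article is to derive the non-linear equation in $d=2$. Theorem \ref{t1} states that, for flips at rate $n$, the field $n^{-3/2}\sum_x\sigma_x\delta_{x/n}$ converges to the solution of
\begin{equation}\label{spde}
\partial_tX=\Delta X-\lambda:\!X^3\!:+\,\mf m X+2\sqrt{\bar c}\;\xi ,
\end{equation}
where $\xi$ is a space-time white noise. Theorem \ref{t2} states that the stationary states converge to the $\Phi^4_2$ measure. To our knowledge, neither limit had been obtained from a particle system with fixed range. Three comments are in order.

\smallskip\noindent{\it The renormalization.} The infinite constant in $:\!X^3\!:$ appears as a shift of the critical point by $(3\lambda\bar c/\pi)\log n/n$. Half of the shift comes from the fluctuations of the coarse-grained field. The other half comes from distances below $\sqrt n$, and is produced by the Boltzmann--Gibbs principle itself.

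\smallskip\noindent{\it The initial state.} We assume no entropy bound. We ask that polynomials of the spins in squares of side almost $\sqrt n$ have about the same size as under the uniform measure. Product measures with a profile of order $n^{-1/2}$ have this property. Under the hypothesis of Theorem \ref{t2}, every initial state acquires it at any positive time.

\smallskip\noindent{\it The rates.} Apart from two symmetries, the rates are arbitrary. Their details enter the limit only through $\lambda$, $\bar c$ and the location of the critical window.

\smallskip\noindent{\it Discussion of results and outline.} The first main step is a local equilibrium estimate, Theorem \ref{tle}, which takes the place of an entropy bound. It is proved in Section \ref{sle} by induction on the degree. It relies on estimates for the stirring process, gathered in Section \ref{sst}. One of them is a bound of the $v$-function type \cite{DP}, which we deduce from the stability theorem of Borcea, Br\"and\'en and Liggett \cite{BBL}. The second step is a Boltzmann--Gibbs principle which retains the cubic term, Theorem \ref{tbg}. It is proved in Section \ref{sbg} with correctors, in the spirit of the resolvent method \cite{KL}.

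Sections \ref{sno} and \ref{sp1} prove Theorem \ref{t1}. There we use the decomposition of Da Prato and Debussche \cite{DD}, and we borrow from \cite{MW1} the device of modifying the noise after a stopping time. Section \ref{sp2} proves Theorem \ref{t2}. The energy estimate of the appendix follows \cite{MW2,TW}.

\smallskip\noindent{\it Future directions.} Dimension three remains open. There the divergences are polynomial, and the comparison with Gaussian moments in Section \ref{sno} is too crude. We also use that the stirring rates are constant.

\section{Notation and Results}

Let $\Omega_n=\{-1,1\}^{\bb T^2_n}$, and let $\tau_x$ be the translations. Denote by $\nu_m$ the product measure with mean $m$, and set $\nu=\nu_0$. For a function $W$ on $\Omega_n$, let $\nabla_bW$ be its increment when the spins at the ends of the nearest-neighbour bond $b$ are exchanged. Let $\nabla_xW$ be its increment when $\sigma_x$ is flipped.

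Fix a strictly positive function $c$ of the spins in a finite set $\Lambda\ni0$. Assume that $c$ is invariant under $\sigma\mapsto-\sigma$ and under the reflection $x\mapsto-x$ of the lattice. Let
\[
f=-2\sigma_0c,\qquad \mtt p(m)=E_{\nu_m}[f],\qquad \bar c=E_\nu[c].
\]
The polynomial $\mtt p$ is odd. We assume that $c$ is critical:
\[
\mtt p'(0)=0,\qquad \lambda:=-\mtt p'''(0)/6>0 .
\]
Let $c_n$ be rates with the same support and symmetries, such that $\|c_n-c\|_\infty=O(\log n/n)$. Define $f_n$, $\mtt p_n$, $\lambda_n$ from $c_n$ in the same way. Fix $\mf m\in\bb R$ and assume that
\begin{equation}\label{tune}
n\,\mtt p_n'(0)=\frac{3\lambda\bar c}{\pi}\log n+\mf a_*+\mf m+o(1).
\end{equation}
The constant $\mf a_*$ depends only on $c$ and is defined in \eqref{astar}.

\begin{example}
The rates $1-a\sigma_0(\sigma_{e_1}+\sigma_{-e_1})+a^2\sigma_{e_1}\sigma_{-e_1}$ of \cite{DFL} have reaction term $(4a-2)m-2a^2m^3$. They are critical at $a=1/2$, with $\lambda=1/2$ and $\bar c=1$.
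\end{example}

Set $\eps=n^{-1/2}$. Let $\sigma(t)$ be the Markov chain with generator
\[
\mc L=\Lex+\eps^2\LG,\qquad \Lex=\sum_b\nabla_b,\qquad \LG=\sum_xc_n(\tau_x\sigma)\nabla_x .
\]
In the diffusive time scale the generator is $n^2\Lex+n\LG$. The fluctuation field is
\[
X^n_t=n^{-3/2}\sum_{x\in\bb T^2_n}\sigma_x(n^2t)\,\delta_{x/n}.
\]

Every function on $\Omega_n$ is a polynomial $W=\sum_Bw(B)\sigma_B$, where $\sigma_B=\prod_{x\in B}\sigma_x$. We write $\|W\|_q$, $q=1,2$, for the $\ell^q$ norm of $w$. Thus $|W|\le\|W\|_1$, and $\|W\|_2$ is the norm of $L^2(\nu)$.

\subsection*{The limit equation}
Let $\mc H_s$ be the Sobolev spaces on $\bb T^2$, and let $\mc C^s$ be the closure of the smooth functions in the Besov space $B^s_{\infty,\infty}$. We use the standard embedding, product and heat kernel estimates in these spaces \cite{BCD}. Fix $\alpha=1/50$. Let $\gamma_k=4\pi^2|k|^2$ and
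\[
Z_t=2\sqrt{\bar c}\int_0^te^{(t-s)\Delta}\xi(ds),\qquad
\mf c(\delta)=2\bar c\sum_{k\in\bb Z^2\setminus\{0\}}\frac{e^{-2\delta\gamma_k}}{\gamma_k}.
\]
Let $H_q(z,\mf c)$ be the Hermite polynomials, so that $H_1=z$, $H_2=z^2-\mf c$ and $H_3=z^3-3\mf cz$. As $\delta\to0$, $H_q(e^{\delta\Delta}Z,\mf c(\delta))$ converges to a limit $Z^{:q:}$ in $L^p(0,T;\mc C^{-\alpha})$ for all $p<\infty$. The solution of \eqref{spde} is $X=Z+v$, where
\begin{equation}\label{veq}
v_t=e^{t\Delta}X_0+\int_0^te^{(t-s)\Delta}\big[-\lambda(v^3+3v^2Z+3vZ^{:2:}+Z^{:3:})+\mf m(v+Z)\big]ds .
\end{equation}
We use two known facts.
\begin{itemize}
\item For $X_0\in\mc C^{-\alpha}$, equation \eqref{veq} has almost surely a unique global solution such that $\|v_t\|_{\mc C^{-\alpha}}+t^{2\alpha}\|v_t\|_{\mc C^{3\alpha}}$ is bounded on bounded intervals \cite{DD,MW2,TW}.
\item The process $X$ has a unique invariant probability measure on $\mc C^{-\alpha}$ \cite{RZZ,TW}. It is the $\Phi^4_2$ measure, with formal density
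\[
\exp\Big\{-\frac1{2\bar c}\int\Big(\frac12|\nabla X|^2+\frac\lambda4:\!X^4\!:-\frac{\mf m}2:\!X^2\!:\Big)\Big\}.
\]
\end{itemize}

\begin{theorem}\label{t1}
Let $\mu_n$ be the law of $\sigma(0)$. Assume that
\begin{itemize}
\item[(a)] for all $\beta>0$, $k\ge1$ and $p\ge2$, there is a constant $C$ such that $\|W\|_{L^p(\mu_n)}\le Cn^\beta\|W\|_2$ for all $n$ and all $W$ of degree at most $k$ supported in a square of side $n^{1/2-\beta}$;
\item[(b)] $e^{\Delta/n}X^n_0$ converges in law in $\mc C^{-\alpha}$ to a random element $X_0$.
\end{itemize}
Then, for every $T>0$, $X^n$ converges in law in $D([0,T],\mc H_{-3})$ to the solution of \eqref{spde} with initial condition $X_0$, independent of $\xi$.
\end{theorem}

For instance, let $u$ be continuous on $\bb T^2$. By hypercontractivity, the product measures with means $n^{-1/2}u(x/n)$ satisfy (a) and (b), with $X_0=u$.

\begin{theorem}\label{t2}
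Assume in addition that $\mtt p(m)<0$ for $0<m\le1$. Then, for arbitrary initial laws and every $t>0$, the sequence $e^{\Delta/n}X^n_t$ is tight in $\mc C^{-\alpha}$. Under the stationary state of the chain, $X^n_0$ converges in law in $\mc H_{-3}$ to the $\Phi^4_2$ measure, and $X^n$ converges to the stationary solution of \eqref{spde}.
\end{theorem}

\section{Sketch of the proof}\label{ssk}

Time is microscopic until the end of Section \ref{sbg}, and runs up to $Tn^2$. Let $P_s=e^{s\Lex}$. Let $p_s$ be the heat kernel of the lattice Laplacian, which is also denoted by $\Delta$. On functions of $x$, $P_s$ acts as convolution with $p_s$.

\subsection*{Conventions}
Fix small constants $0<\kappa<\theta$, and let
\[
K=n^\kappa,\qquad K\le\ell\le\eps^{\theta-1},\qquad r=\ell^2,\qquad m=\sum_yp_r(y)\sigma_y .
\]
We write $m_x(t)$ for $\tau_xm$ evaluated at $\sigma(t)$. In the expression $K^C$, the exponent depends only on $\Lambda$ and may change from line to line. We always take $\kappa$ so small that $K^C\eps^{\theta/2}\le1$ for the finitely many exponents which occur.

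The symbol $\lesssim$ means inequality up to a constant independent of $n$ and $\ell$. The symbol $\lle$ allows in addition a power of $\log n$. These constants may depend on the degrees and moments involved. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-M})$ for every $M$.

A polynomial is \emph{local} if it has bounded degree and is supported in a square of side $O(\ell\log^2n)$. In time $s$, a random walk travels less than $\sqrt{1+s}\,\log^2n$ w.o.p. Hence, up to an error whose norm $\|\cdot\|_1$ is $O(n^{-M})\|W\|_1$ for every $M$, $P_s$ enlarges the support of $W$ by at most this distance. Such errors are negligible everywhere and we omit them. In particular, $P_s$ preserves locality for $s\le r$.

Suprema over real parameters are handled by union bounds. The total jump rate is $O(n^2)$. So there are $O(n^4)$ jumps w.o.p., and with probability $1-O(n^{-M})$ they are all $n^{-M-6}$ apart. Our test functions depend on finitely many parameters, with Lipschitz constants polynomial in $n$. Suprema over times and parameters thus reduce to maxima over grids of polynomial size. For a stochastic convolution, we put the terminal time of the kernel on the grid and use a maximal inequality.

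We use two martingale inequalities. The first is Freedman's: if $\langle N\rangle\le a^2$ and the jumps of $N$ are at most $a$, then $\sup|N|\le a\log^2n$ w.o.p. The second is the Burkholder--Rosenthal inequality
\begin{equation}\label{bdg}
\|\sup|N|\,\|_{L^p}\lesssim\|\langle N\rangle^{1/2}\|_{L^p}+\|\sup|\text{jumps of }N|\,\|_{L^p},\qquad p\ge2 .
\end{equation}

\subsection*{The semi-martingale decomposition}
Let $\Gamma$ be the heat kernel of $\bb T^2$. Given a terminal time $t$, write $\varsigma=t-s+r$. A \emph{kernel} is one of the functions
\[
G_s(x)=p_\varsigma(x-x_0),\qquad G_s(x)=n^{-2}\,\Gamma_{\varsigma/n^2}\big((x-x_0)/n\big),\qquad s\le t ,
\]
where $x_0$ need not be a lattice point in the second case. With $g_s(x)=\varsigma^{-1}(1+|x-x_0|/\sqrt\varsigma)^{-3}$, kernels satisfy
\begin{equation}\label{ker}
|\nabla^jG_s|\lesssim\varsigma^{-j/2}g_s,\qquad |\partial_sG_s|\lesssim\varsigma^{-1}g_s,\qquad
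\sum_xg_s\lesssim1,\qquad \sum_xg_s^2\lesssim\varsigma^{-1}.
\end{equation}
Since $\mc L\sigma_x=\Delta\sigma_x+\eps^2\tau_xf_n$, for $t_*\le t$ we have
\begin{equation}\label{duh}
\Big[\sum_xG_s\sigma_x(s)\Big]_{s=t_*}^{s=t}
=\int_{t_*}^t\sum_x\big\{\sigma_x(\partial_s+\Delta)G_s+\eps^2G_s\,\tau_xf_n\big\}ds+z_t(G).
\end{equation}
Here $z_t(G)$ is the terminal value of a martingale, whose bracket grows at rate
\begin{equation}\label{qv}
\sum_{b=\{x,y\}}(\sigma_x-\sigma_y)^2\big(G_s(x)-G_s(y)\big)^2+4\eps^2\sum_xc_n(\tau_x\sigma)G_s(x)^2 .
\end{equation}
By \eqref{ker}, the bracket is $\lesssim\ell^{-2}+\eps^2\log n$ and the jumps are $\lesssim\ell^{-2}$. Hence $|z_t(G)|\lle1/\ell$ w.o.p., uniformly in $t$ and $x_0$.

\subsection*{The two main estimates}
Let
\[
\mf t=\inf\{t\ge0:\|m(t)\|_\infty>K/\ell\}.
\]
Set $t_*=r\log n$ for an arbitrary initial law, and $t_*=0$ if hypothesis (a) holds. For $t_*=r\log n$ the estimates below are uniform in the initial law.

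\begin{theorem}[Local equilibrium]\label{tle}
For every local $W$ of degree at most $k$, every $p\ge2$ and $t_*\le t\le Tn^2$,
\[
\|W(\sigma(t))\,\mathbf 1\{t<\mf t\}\|_{L^p}\lle K^k\|W\|_2 .
\]
\end{theorem}

By Markov's inequality and a union bound, it follows that w.o.p.
\begin{equation}\label{path}
|W(\sigma(t))|\le K^{k+1}\|W\|_2+n^{-10}\quad\text{for all }t_*\le t<\mf t\wedge Tn^2 .
\end{equation}
This holds simultaneously for all $W$ in each of the families used below.

Here is a first consequence. Let $V$ be a function of bounded range with $E_\nu[V]=0$. Partition the torus into rectangles $Q$ with sides of order $\ell$. Applying \eqref{path} in each of them gives
\begin{equation}\label{avg}
\Big|\sum_xH(x)\,\tau_xV\Big|\le K^C\ell\sum_Q\max_Q|H|+n^{-8}.
\end{equation}
The right-hand side is $\lesssim K^C/\ell$ if $|H|\lesssim g_s$.

Write $f_n=\sum_ya_y\sigma_y+f^\sharp$, where $f^\sharp$ contains the monomials of degree $3,5,\dots$

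\begin{theorem}[Boltzmann--Gibbs principle]\label{tbg}
There are a number $\bar\omega$ and a local polynomial $R$, of degree bounded in terms of $\Lambda$, with
\begin{equation}\label{Rb}
\bar\omega=-\frac{3\lambda\bar c}{2\pi}\log r+\mf a_1+o(1),\qquad \|R\|_2\lle\eps^2\ell^{-2}+\eps^4\ell ,
\end{equation}
where $\mf a_1$ depends only on $c$, such that the following holds. Let $\mf b=\mtt p_n'(0)+\eps^2\bar\omega$. Then w.o.p., for all $t_*\le t<\mf t\wedge Tn^2$ and all kernels $G$ with terminal time $t$,
\[
\Big|\int_{t_*}^t\sum_xG_s(x)\,\tau_x\big[f_n-P_rf^\sharp-\mf b\,m-R\big](\sigma(s))\,ds\Big|\le K^C .
\]
\end{theorem}

The polynomial $P_rf^\sharp$ is close to $-\lambda$ times the Wick cube of $m$. For $\ell$ slightly smaller than $\sqrt n$, Theorem \ref{tbg} therefore turns \eqref{duh} into a regularized $\Phi^4_2$ equation for $m/\eps$, valid up to time $\mf t$. It then remains to show that the noise converges and that $\mf t$ is not reached. For Theorem \ref{t2} we use the same estimates at all smaller scales $\ell$. They bring the magnetization down from order $1$ to nearly order $\eps$.

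\section{Estimates on the stirring process}\label{sst}

We have $P_s\sigma_B=\sum_Cq_s(B,C)\sigma_C$. The symmetric Markov kernel $q_s$ is that of the set $B_s$ transported by the stirring. In particular, $P_s$ preserves degrees and contracts $\|\cdot\|_1$ and $\|\cdot\|_2$.

We use the following result of \cite{BBL}. Let $\eta\in\{0,1\}^S$ be the state of a symmetric exclusion process on a finite set $S$, started from a deterministic configuration. Then its law is strongly Rayleigh. This means that, for each $B\subset S$, the polynomial $E\prod_{x\in B}z_x^{\eta_x}$ does not vanish when all $z_x$ lie in the open upper half-plane. Such laws satisfy $E\prod_{x\in B}\eta_x\le\prod_{x\in B}E\eta_x$.

\begin{lemma}\label{l1}
Let $B$ have bounded cardinality, let $s\lesssim n^2$, and put $\epsilon_s=\log(2+s)/(1+s)$.
\begin{itemize}
\item[(a)] $q_s(B,C)\lesssim(1+s)^{-|B|}$. The probability that $B_s$ contains $j$ points within a bounded distance of each other is $\lesssim(1+s)^{1-j}$.
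\item[(b)] At time $s$, the total variation distance between labelled stirring particles started from the points of $B$ and independent walks started from the same points is $\lesssim\epsilon_s$.
\item[(c)] Run the stirring from a configuration $\sigma$, and let $h=P_s\sigma$. Then $|E\prod_{x\in B}(\sigma_x(s)-h_x)|\lesssim\epsilon_s^{|B|/2}$.
\item[(d)] If $W$ has bounded degree, $\int_0^\infty\big(\sum_b\|\nabla_bP_sW\|_1\big)^2ds\lesssim\log n\,\|W\|_1^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $P(C\subset B_s)\le\prod_{y\in C}P(y\in B_s)$. Each factor is $\lesssim(1+s)^{-1}$, and $\sum_yP(y\in B_s)=|B|$. Both claims follow.

(b) On distinct positions, the two generators differ only if two particles are neighbours. The difference is then a mixed second difference in their two positions. Applied to the independent semigroup at time $u$ acting on a function bounded by $1$, it is $\lesssim(1+u)^{-1}$. By Duhamel's formula and (a), the distance is $\lesssim\int_0^s(1+u)^{-1}(1+s-u)^{-1}du\lesssim\epsilon_s$.

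(c) Let $Q(z)=E\prod_{x\in B}(z+\sigma_x(s)-h_x)$. With $\eta_x=(1+\sigma_x(s))/2$,
\[
z+\sigma_x(s)-h_x=(z-h_x-1)\Big(1+\frac2{z-h_x-1}\Big)^{\eta_x}.
\]
If $z$ is not real, the bases of these powers all lie in the same open half-plane. The generating polynomial has real coefficients, so $Q(z)\ne0$. Thus the monic polynomial $Q$ has only real roots. Their sum is $0$. The sum of their squares is therefore $-\sum_{x\ne y}{\rm Cov}(\sigma_x(s),\sigma_y(s))$, which is $\lesssim\epsilon_s$ by (b). Each root is thus $\lesssim\epsilon_s^{1/2}$ in absolute value, and $|Q(0)|$ is the product of these absolute values.

(d) By Minkowski's inequality we may take $W=\sigma_B$. Let $q=q_s(B,\cdot)$, let $C^b$ be the image of $C$ under the exchange at $b$, and put
\[
I(s)=\sum_{b,C}\big(\sqrt{q(C^b)}-\sqrt{q(C)}\big)^2 .
\]
At most $4|B|$ bonds move a given set $C$. By the Schwarz inequality, $(\sum_b\|\nabla_bP_sW\|_1)^2\lesssim I(s)$. The entropy $-\sum q\log q$ increases at rate at least $2I(s)$, and it stays between $0$ and $2|B|\log n$.
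\end{proof}

We turn to the flips. Write $f_n=\sum_{A\subset\Lambda}f_A\sigma_A$, where only odd $|A|$ occur. Then
\begin{equation}\label{LG}
\LG\sigma_B=\sum_{x\in B}\sum_Af_A\,\sigma_{(B\setminus\{x\})\triangle(x+A)} .
\end{equation}
So $\LG$ preserves the parity of the degree and raises it by at most $D=|\Lambda|$. Call $B$ \emph{clustered} if two distinct points of $B$ differ by an element of $\Lambda-\Lambda$. Let $\chi$ be the projection on clustered monomials.

\begin{lemma}\label{l2}
Let $W$ have bounded degree and let $s\lesssim n^2$.
\begin{itemize}
\item[(a)] If all monomials of $W$ have degree at least $j$, then $\|P_sW\|_2\lesssim(1+s)^{-j/2}\|W\|_1$.
\item[(b)] $\|\chi P_sW\|_q\lesssim(1+s)^{-1/q}\|W\|_q$ for $q=1,2$.
\item[(c)] $\|\LG W\|_1\lesssim\|W\|_1$. If $P_sW$ is supported in a square of side $L$, then
\[
\|\LG P_sW\|_2\lesssim\big(1+L(1+s)^{-1/2}\big)\|W\|_2 .
\]
\end{itemize}
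\end{lemma}

\begin{proof}
Part (a) follows from $\|P_s\sigma_B\|_2^2=q_{2s}(B,B)$. For (b), Jensen's inequality gives
\[
\|\chi P_sW\|_q^q\le\sum_B|w(B)|^q\,P(B_s\text{ is clustered}),
\]
and we apply Lemma \ref{l1}(a).

For (c), each $B$ produces a bounded number of terms in \eqref{LG}. A given set $B'$ is produced by a bounded number of non-clustered sets, because in that case $x+A\subset B'$. It is produced by $O(L^2)$ sets contained in the square, because $x$, $A$ and $B'$ determine $B$. By Schur's test,
\[
\|\LG P_sW\|_2\lesssim\|P_sW\|_2+L\|\chi P_sW\|_2 ,
\]
and (b) completes the proof.
\end{proof}

\section{Local equilibrium}\label{sle}

\begin{proof}[Proof of Theorem \ref{tle}]
Fix $p$, and write $[W]_t=\|W(\sigma(t))\mathbf 1\{t<\mf t\}\|_{L^p}$. Let $S(j,k)$ be the following statement: there is $N$ such that
\[
[W]_t\lle K^k\|W\|_2+K^{-j}\|W\|_1
\]
for all local $W$ of degree at most $k$ and all $t\ge Nr$, or all $t\ge0$ under hypothesis (a).

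The statements $S(0,k)$ and $S(j,0)$ are trivial. We show that $S(j,k+D)$ and $S(j+1,k-1)$ imply $S(j+1,k)$. By induction on $j$, and on $k$ for fixed $j$, all the statements then hold. Since $\|W\|_1\lesssim n^k\|W\|_2$, the theorem follows by taking $j$ large.

Let $t\ge r$. Apply Dynkin's formula to $P_{t-u}W(\sigma(u))$. On the event $\{t<\mf t\}$,
\begin{equation}\label{dyn}
W(\sigma(t))=P_rW(\sigma(t-r))+\eps^2\int_0^r\LG P_sW(\sigma(t-s))\,ds+N_t ,
\end{equation}
where $N$ is a martingale started at time $t-r$ and stopped at $\mf t$.

\smallskip\noindent{\it The first term.} Since $t-r<\mf t$, Lemma \ref{l1}(c) gives $|P_r\sigma_B|\lesssim(K/\ell)^{|B|}$ at the configuration $\sigma(t-r)$. The support of $W$ contains $\lle\ell^{2i}$ sets of cardinality $i$. By the Schwarz inequality, the first term is $\lle K^k\|W\|_2$.

Under hypothesis (a) and for $t<r$, we start the formula at time $0$ instead. The first term is then $P_tW(\sigma(0))$, whose $L^p$ norm is $\lesssim K\|W\|_2$.

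\smallskip\noindent{\it The second term.} By Lemma \ref{l2}(c), $\int_0^r\|\LG P_sW\|_q\,ds\lle\ell^2\|W\|_q$ for $q=1,2$. By $S(j,k+D)$, the $L^p$ norm of the second term on $\{t<\mf t\}$ is
\[
\lle\eps^2\ell^2\big(K^{k+D}\|W\|_2+K^{-j}\|W\|_1\big).
\]
This has the required size, because $\eps^2\ell^2K^{D+1}\le1$.

\smallskip\noindent{\it The martingale.} Let $U=P_sW$. For a bond $b=\{x,y\}$ we have $\nabla_bU=(\sigma_y-\sigma_x)U_b$, and for a site $x$ we have $\nabla_xU=-2\sigma_xU_x$. The polynomials $U_b$ and $U_x$ are local, of degree at most $k-1$, and do not depend on the spins which are changed. For $q=1,2$,
\[
\|U_b\|_q\le\|\nabla_bU\|_q,\qquad \sum_x\|U_x\|_q^q\le k\|U\|_q^q .
\]
For $i$ a bond or a site, put $J_i(s)=K^{k-1}\|U_i\|_2+K^{-j-1}\|U_i\|_1$. By $S(j+1,k-1)$, the corresponding jump of $N$ has $L^p$ norm $\lle J_i(s)$. It occurs at rate at most $\varrho_i$, where $\varrho_b=1$ and $\varrho_x\lesssim\eps^2$. In \eqref{bdg}, bound the $p$-th power of the largest jump by the sum of the $p$-th powers of all jumps. This gives
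\[
\|N_t\|_{L^p}\lle\Big(\int_0^r\sum_i\varrho_iJ_i(s)^2ds\Big)^{1/2}+\sup_{i,s}J_i(s).
\]
For the bonds, use the energy inequality $\int_0^\infty\sum_b\|\nabla_bP_sW\|_2^2ds\le\|W\|_2^2$ and Lemma \ref{l1}(d). For the sites, use $\eps^2r\le1$. The right-hand side is then $\lle K^{k-1}\|W\|_2+K^{-j-1}\|W\|_1$. This proves $S(j+1,k)$.
\end{proof}

\section{The Boltzmann--Gibbs principle}\label{sbg}

Let $\mc S=\int_0^rP_s\,ds$, so that $\Lex\mc S=P_r-I$. Write
\[
\LG P_sf^\sharp=\omega_s+V_s ,
\]
where $\omega_s$ has degree one and $V_s$ contains the degrees $3,5,\dots$ Let $\omega=\int_0^r\omega_s\,ds$ and $V=\int_0^rV_s\,ds$. Let $\bar\omega$ be the sum of the coefficients of $\omega$. Define
\[
\Psi=\mc S(f^\sharp+\eps^2V),\qquad R=\eps^2P_rV+\eps^4\LG\mc SV .
\]
Expanding $\mc L\Psi$ gives the identity
\begin{equation}\label{nf}
f^\sharp=P_rf^\sharp+\eps^2\omega+R-\mc L\Psi .
\end{equation}

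\begin{lemma}\label{l3}
We have $\|\omega\|_1\lle1$, $\|V\|_2\lle1$, $\|\mc SV\|_2\lle\ell$, $\|\Psi\|_2\lle1$, and $\|R\|_2\lle\eps^2\ell^{-2}+\eps^4\ell$.
\end{lemma}

\begin{proof}
Only clustered sets can lose degree under $\LG$. Hence $\|\omega_s\|_1\lesssim(1+s)^{-1}$ by Lemma \ref{l2}(b).

Apply Lemma \ref{l2}(c), with time $s/2$, to $P_{s/2}f^\sharp$. Together with Lemma \ref{l2}(a), this gives $\|V_s\|_2\lle(1+s)^{-3/2}$. Also $\|V_s\|_1\lesssim1$. The same two bounds then yield
\[
\|P_uV_s\|_2\lle(1+s+u)^{-3/2},\qquad \|\LG P_uV_s\|_2\lle(1+u)^{-1/2}(1+s+u)^{-1}.
\]
Integrating, we get $\|V\|_2\lle1$ and $\|\mc SV\|_2+\|\LG\mc SV\|_2\lle\ell$. Since $\|\mc Sf^\sharp\|_2\lesssim1$, we also get $\|\Psi\|_2\lle1$.

It remains to show that $\|P_rV\|_2\lle\ell^{-2}$. By Lemma \ref{l2}(a), the terms of degree at least five contribute $\lesssim r\ell^{-5}$.

Let $V'_s$ be the part of degree three of $V_s$. If $B$ is not clustered, $\LG\sigma_B$ has a part of degree three only when $|B|=3$. Since $a_y=a_{-y}$, this part equals
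\[
\Big(3\,\mtt p_n'(0)+\frac12\sum_x\sum_{y\ne0}a_y\nabla_{x,x+y}\Big)\sigma_B ,
\]
where $\nabla_{x,x+y}$ is the increment under the exchange of $\sigma_x$ and $\sigma_{x+y}$. Such an exchange is a product of a bounded number of nearest-neighbour exchanges, and each of these is an isometry for $\|\cdot\|_1$. Therefore
\[
\|V'_s\|_1\lesssim|\mtt p_n'(0)|+\sum_b\|\nabla_bP_sf^\sharp\|_1+\|\chi P_sf^\sharp\|_1 .
\]
By \eqref{tune}, Lemma \ref{l1}(d) and Lemma \ref{l2}(b), $\int_0^r\|V'_s\|_1ds\lle\ell$. The contribution of $V'_s$ to $\|P_rV\|_2$ is thus $\lle\ell\cdot\ell^{-3}$.
\end{proof}

\begin{lemma}\label{l4}
The number $\bar\omega$ satisfies \eqref{Rb}.
\end{lemma}

\begin{proof}
Let $\varpi_n(s)$ be the sum of the coefficients of $\omega_s$. In \eqref{LG}, a set $B$ with $|B|\ge3$ produces a singleton in two ways. Either $|B|=3$, $A=\{y\}$ and $x+y\in B\setminus\{x\}$. Or $x+A$ contains at least two points of $B\setminus\{x\}$. By Lemma \ref{l1}(a), the second case contributes $O((1+s)^{-2})$.

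For the first case, let $Q_s$ be the transition kernel of the difference of two stirring particles. It is symmetric and $\lesssim(1+s)^{-1}$. The same is true of its analogue $p_{2s}$ for independent walks. Insert Lemma \ref{l1}(b) in the identity
\[
Q_s(y_0,y)=\sum_zQ_{s/2}(y_0,z)\,Q_{s/2}(y,z).
\]
For bounded $y_0,y\ne0$ and $s\le r$, we obtain
\[
Q_s(y_0,y)=p_{2s}(y-y_0)+O\Big(\frac{\epsilon_s}{1+s}\Big)=\frac1{8\pi(1+s)}+O\big((1+s)^{-3/2}\big).
\]
Three particles form six ordered pairs. Moreover, $\sum_{|A|=3}f_A=-\lambda_n$, and
\[
\sum_{y\ne0}a_y=\mtt p_n'(0)+2E_\nu[c_n]=2\bar c+O(\log n/n).
\]
Hence
\[
\varpi_n(s)=-\frac{3\lambda\bar c}{2\pi(1+s)}+O\big((1+s)^{-3/2}\big)+O\Big(\frac{\log n}{n(1+s)}\Big).
\]
For fixed $s$, $\varpi_n(s)$ converges to the quantity $\varpi(s)$ defined in the same way on $\bb Z^2$ with the rates $c$. By dominated convergence, \eqref{Rb} holds with
\[
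\mf a_1=\int_0^\infty\Big(\varpi(s)+\frac{3\lambda\bar c}{2\pi(1+s)}\Big)ds .\qedhere
\]
\end{proof}

We can now define the constant in \eqref{tune}:
\begin{equation}\label{astar}
\mf a_*=\lim_{\delta\to0}\Big(3\lambda\,\mf c(\delta)-\frac{3\lambda\bar c}{2\pi}\log\frac1\delta\Big)-\mf a_1 .
\end{equation}
The limit exists because $\mf c(\delta)=4\bar c\int_\delta^\infty(\Gamma_{2t}(0)-1)\,dt$.

\begin{proof}[Proof of Theorem \ref{tbg}]
By \eqref{nf}, the polynomial in brackets is the sum of $-\mc L\Psi$ and of the linear polynomial $\sum_ya_y\sigma_y+\eps^2\omega-\mf b\,m$.

\smallskip\noindent{\it The linear terms.} After summation against $G_s$, they become $\sum_xH_s(x)\sigma_x$, with
\[
H_s=\big(a*G_s-\mtt p_n'(0)G_s\big)+\eps^2(\omega*G_s-\bar\omega G_s)+\mf b\,(G_s-P_rG_s).
\]
The sequence $a$ is even, $\omega$ is local, $\|\omega\|_1\lle1$ and $|\mf b|\lle\eps^2$. So \eqref{ker} gives
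\[
|H_s|\lle(\varsigma^{-1}+\eps^2\ell\,\varsigma^{-1/2})\,g_s .
\]
By \eqref{avg}, the time integral is $\lle K^C(\ell^{-1}+\eps^2n)\lesssim K^C$.

\smallskip\noindent{\it The corrector.} Let $\Phi_s=\sum_xG_s(x)\tau_x\Psi$. Then
\[
\int_{t_*}^t\mc L\Phi_s\,ds=\Phi_t(\sigma(t))-\Phi_{t_*}(\sigma(t_*))-\int_{t_*}^t\partial_s\Phi_s\,ds-N_t ,
\]
where $N$ is a martingale. By \eqref{path} and Lemma \ref{l3}, $|\tau_x\Psi|\le K^C$ before $\mf t$. By \eqref{ker}, the first three terms are then $\lle K^C$.

The jumps $\nabla_b\Phi_s$ and $\nabla_x\Phi_s$ of $N$ are local polynomials. By \eqref{path} and Freedman's inequality, it is enough to show that
\begin{equation}\label{dir}
\sum_b\|\nabla_b\Phi_s\|_2^2+\eps^2\sum_x\|\nabla_x\Phi_s\|_2^2\lle\sum_xG_s(x)^2 .
\end{equation}
Indeed, the right-hand side is at most of order one, and its time integral is $\lle1$.

If $U$ is local and odd, its distant translates are orthogonal in $L^2(\nu)$. Hence
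\begin{equation}\label{orth}
\Big\|\sum_xG_s(x)\tau_xU\Big\|_2^2\lle\ell^2\|U\|_2^2\sum_xG_s(x)^2 .
\end{equation}
With $U=\Psi$, this bounds the second sum in \eqref{dir}, since $\eps\ell\le1$.

For the first sum, write $\Phi_s=\mc SW+\mc SW'$, with $W=\sum_xG_s(x)\tau_xf^\sharp$ and $W'=\eps^2\sum_xG_s(x)\tau_xV$. By the spectral theorem,
\[
\sum_b\|\nabla_b\mc SW\|_2^2\le2\langle W,\mc SW\rangle_\nu ,
\]
and the same holds for $W'$. Since $W=\chi W$, Lemma \ref{l2}(b) gives $\langle W,P_uW\rangle_\nu\lesssim(1+u)^{-1}\|W\|_2^2$. Also $\|W\|_2^2\lesssim\sum_xG_s(x)^2$, so $W$ contributes the required amount. Finally, by \eqref{orth} and Lemma \ref{l3},
\[
\langle W',\mc SW'\rangle_\nu\le\|W'\|_2\|\mc SW'\|_2\lle\eps^4\ell^3\sum_xG_s(x)^2 .
\]
This proves \eqref{dir}.
\end{proof}

We need two descriptions of the main term.

\begin{lemma}\label{l5}
{\rm(a)} $\|P_rf^\sharp+\lambda_nH_3(m,p_{2r}(0))\|_2\lesssim\ell^{-7/2}$.

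{\rm(b)} If $\|P_r\sigma\|_\infty\le K/\ell$, then $|P_rf^\sharp-\mtt p_n(m)+\mtt p_n'(0)m|\lle K^2\ell^{-3}$ at $\sigma$.
\end{lemma}

\begin{proof}
(a) The monomials of degree at least five contribute $\lesssim\ell^{-5}$. Let $|A|=3$, and compare the law at time $r$ of three labelled stirring particles started from $A$ with $p_r^{\otimes3}$. By Lemma \ref{l1}, the difference is $\lesssim\ell^{-1}$ in $\ell^1$ and $\lesssim\ell^{-6}$ in $\ell^\infty$. It is therefore $\lesssim\ell^{-7/2}$ in $\ell^2$. On the other hand,
\[
\sum_{y_1,y_2,y_3\text{ distinct}}\ \prod_{i}p_r(y_i)\sigma_{y_i}=H_3(m,p_{2r}(0))+2\sum_yp_r(y)^3\sigma_y ,
\]
and the last sum has norm $\lesssim\ell^{-5}$.

(b) Let $h=P_r\sigma$, and expand $P_r\sigma_A$ in the centred moments of Lemma \ref{l1}(c). For $|A|\ge3$ this gives $\prod_{y\in A}h_y$, up to an error $\lle K\ell^{-3}$. Since $|\nabla h|\lesssim1/\ell$, the product equals $m^{|A|}+O(K^2\ell^{-3})$.
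\end{proof}

\section{Convergence of the noise}\label{sno}

In this section and the next, hypothesis (a) holds and time is macroscopic. We write $\mf t$ for the former $\mf t/n^2$. Fix $p=400$ and $\theta<1/(10p)$, and let
\[
\ell=\eps^{\theta-1},\qquad \rho=\ell/n=\eps^{1+\theta},\qquad \mf v=(\eps\ell)^{-1}=\eps^{-\theta},\qquad
\mf c_n=\eps^{-2}p_{2r}(0)+\mf c(\rho^2).
\]
Note that $\mf c_n\lesssim\mf v^2$.

Let $M^n_t(F)$ be the martingale part of $X^n_t(F)$. Let $\bar M^n$ be an independent Gaussian martingale, with bracket
\[
t\int_{\bb T^2}(4\bar cF^2+2\eps^2|\nabla F|^2).
\]
After time $\mf t$, we replace the increments of $M^n$ by those of $\bar M^n$. Define
\[
Z^n_t=\int_0^te^{(t-s+\rho^2)\Delta}\,dM^n_s ,
\]
and define $\bar Z^n$ from $\bar M^n$ in the same way. Before $\mf t$, $Z^n_t(u)=z(G)/\eps$ for a kernel $G$. So $\|Z^n_t\|_\infty\lle\mf v$ for all $t<\mf t\wedge T$, w.o.p.

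\begin{proposition}\label{pno}
The process $Z^n$ converges in law to $Z$ in $D([0,T],\mc H_{-3})$. Jointly with it, $H_q(Z^n,\mf c_n)$ converges to $Z^{:q:}$ in $L^p(0,T;\mc C^{-\alpha})$, for $q=1,2,3$. The limit is asymptotically independent of $\sigma(0)$. For each $t$, $\|Z^n_t\|_{\mc C^{-\alpha/2}}$ is bounded in probability.
\end{proposition}

\begin{proof}
{\it Step 1: The linear process.} Fix smooth functions $F$ and $F'$. By \eqref{qv} and \eqref{avg}, $\langle M^n(F),M^n(F')\rangle_t$ converges in probability to $4\bar c\,t\int FF'$. The jumps tend to $0$ uniformly. By the martingale central limit theorem \cite{JS}, any finite family of Fourier modes of $M^n$ converges to the corresponding Brownian motions. Since the limit bracket is deterministic, the limit is independent of the initial $\sigma$-field.

Integrating by parts in time, the modes of $Z^n$ converge as well, and $E\sup_t|\widehat{Z^n_t}(k)|^2\lesssim1+|k|^2$. This gives convergence in $D([0,T],\mc H_{-3})$.

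\smallskip\noindent{\it Step 2: Comparison of moments.} We claim that for $j\le3p$, uniformly in $t$ and $u_1,\dots,u_j$,
\begin{equation}\label{mom}
\Big|E\prod_{i\le j}Z^n_t(u_i)-E\prod_{i\le j}\bar Z^n_t(u_i)\Big|\lesssim K^C\ell^{-1}\mf v^j .
\end{equation}
By polarization, it is enough to consider the $j$-th moment of $S=\sum_i\pm Z^n_t(u_i)$. This variable is the terminal value of a martingale with bracket $\lesssim\mf v^2$ and jumps $\lesssim\mf v/\ell$. By \eqref{bdg}, its moments of order $i$ are $\lesssim\mf v^i$.

Let $s^2$ be the variance of the Gaussian analogue of $S$. In \eqref{qv}, use \eqref{avg} to replace $(\sigma_x-\sigma_y)^2$ and $c_n$ by their $\nu$-means. Then replace sums by integrals, at a relative cost $1/\ell$. We find that $|\langle S\rangle-s^2|\le K^C\ell^{-1}\mf v^2$ w.o.p.

In It\^o's formula for $H_j(S,\langle S\rangle)$, only the third-order Taylor remainder of the jumps contributes to the drift. So $|EH_j(S,\langle S\rangle)|\lesssim\ell^{-1}\mf v^j$ for $j\ge1$. Consequently $|EH_j(S,s^2)|\lesssim K^C\ell^{-1}\mf v^j$. Expanding $S^j$ in Hermite polynomials proves \eqref{mom}.

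\smallskip\noindent{\it Step 3: The Wick powers.} Let
\[
D^{n,\delta}_q=H_q(Z^n,\mf c_n)-H_q(e^{\delta\Delta}Z^n,\mf c(\delta)).
\]
By Step 1, it is enough to show that
\begin{equation}\label{wick}
\lim_{\delta\to0}\limsup_{n\to\infty}\int_0^TE\|D^{n,\delta}_q(t)\|^p_{B^{-\alpha/4}_{p,p}}\,dt=0 ,
\end{equation}
because $B^{-\alpha/4}_{p,p}\subset\mc C^{-\alpha/2}$. The $p$-th moment of a Littlewood--Paley block of $D^{n,\delta}_q(t)$ is a combination of the moments in \eqref{mom}. The kernels of the blocks are bounded in $L^1$. So, uniformly over the blocks, replacing $Z^n$ by $\bar Z^n$ costs $\lesssim K^C\ell^{-1}\mf v^{3p}$, which tends to $0$. We may therefore prove \eqref{wick} for $\bar Z^n$.

The mode $k\ne0$ of $\bar Z^n_t$ has variance
\[
e^{-2\rho^2\gamma_k}\,(\eps^2+2\bar c/\gamma_k)\,(1-e^{-2t\gamma_k})\lesssim|k|^{-2+2\theta}.
\]
Suppose first that both Hermite polynomials are taken with the true variances. Their difference then lies in the $q$-th Wiener chaos. We have $(1-\prod_ie^{-\delta\gamma_{k_i}})^2\lesssim\delta^\theta\sum_i|k_i|^{2\theta}$. By Wick's formula, the mode $k$ of the difference has variance $\lesssim\delta^\theta(1+|k|)^{-2+8\theta}$. Its $j$-th block has variance $\lesssim\delta^\theta2^{8\theta j}$, and hypercontractivity gives \eqref{wick}.

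It remains to compare the constants with the true variances. The local central limit theorem gives
\[
\mf c_n-{\rm Var}\,\bar Z^n_t(u)=\mf c(t+\rho^2)-4\bar c\,t+O\big(\eps^2(t+\rho^2)^{-1}\big)+o(1).
\]
Since $2\theta p<1$, this converges in $L^p(0,T)$ to $\mf c(t)-4\bar c\,t$. The difference $\mf c(\delta)-{\rm Var}\,e^{\delta\Delta}\bar Z^n_t(u)$ has the same limit as $n\to\infty$ and then $\delta\to0$. Finally,
\[
H_2(z,\mf c)=H_2(z,\mf c')-(\mf c-\mf c'),\qquad H_3(z,\mf c)=H_3(z,\mf c')-3(\mf c-\mf c')z .
\]
This completes the proof of \eqref{wick}. The same computation, for $q=1$ and fixed $t$, proves the last assertion.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{sp1}

Let $Y_t=e^{\rho^2\Delta}X^n_t$. Each Fourier coefficient of $X^n_t$ is at most $1/\eps$. Hence, deterministically,
\begin{equation}\label{XY}
\|X^n_t-Y_t\|_{\mc H_{-3}}+\|X^n_t-e^{\Delta/n}X^n_t\|_{\mc H_{-3}}\lle\eps .
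\end{equation}
Hypothesis (a), applied to linear polynomials, and the maximum principle show that, for every $\beta>0$, w.o.p.
\begin{equation}\label{init}
\|Y_0\|_\infty+\|m(0)\|_\infty/\eps\le n^\beta\mf v,\qquad \|e^{\eps\Delta}Y_0\|_\infty\le n^\beta .
\end{equation}

\subsection*{The approximate equation}
The following statements hold w.o.p. for all $t<\mf t\wedge T$. By \eqref{path} and the local central limit theorem,
\begin{equation}\label{Ym}
|Y_t(u)-m_x(n^2t)/\eps|\le K^C\eps^{-1}\ell^{-2}\quad\text{if }|u-x/n|\le1/n .
\end{equation}
In particular, $\|Y_t\|_\infty\lesssim K\mf v$.

Apply \eqref{duh} with the Gaussian kernel, and divide by $\eps$. The left-hand side becomes $Y_t-e^{t\Delta}Y_0$. Since $|(\partial_s+\Delta)G_s|\lesssim\varsigma^{-2}g_s$, the corresponding term is $\lesssim\eps^{-1}\ell^{-2}$. To the term containing $f_n$ we apply Theorem \ref{tbg}, at a cost $\eps K^C$, and then Lemma \ref{l5}(a). We bound the remainder polynomials with \eqref{path}. Finally, \eqref{ker} and \eqref{Ym} let us replace the lattice sums by integrals. The result is
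\begin{equation}\label{Yeq}
Y_t=e^{t\Delta}Y_0+Z^n_t+\int_0^te^{(t-s+\rho^2)\Delta}\big[-\lambda_nH_3(Y_s,\mf c_n)+\mf m_nY_s+\mtt r_s\big]ds+\mtt e_t ,
\end{equation}
where
\[
\|\mtt e_t\|_\infty\le\eps^{1/2},\qquad
\|\mtt r_s\|_\infty\le K^C\eps^{-3}\big(\eps^2\ell^{-2}+\eps^4\ell+\ell^{-7/2}\big)\lesssim\eps^{\theta/2},
\]
and
\[
\mf m_n=n\,\mtt p_n'(0)+\bar\omega-3\lambda_n\mf c(\rho^2).
\]
Since $r/\rho^2=n^2$, it follows from \eqref{tune}, \eqref{Rb} and \eqref{astar} that $\mf m_n\to\mf m$.

Let $v^n=Y-Z^n-\mtt e$. Removing $\mtt e$ from the argument of the non-linearity costs $\lesssim\eps^{1/2}(K\mf v)^2$, which we include in $\mtt r$. Thus
\begin{equation}\label{vn}
v^n_t=e^{t\Delta}Y_0+\int_0^te^{(t-s+\rho^2)\Delta}\Big[-\lambda_n(v^n)^3+\sum_{j=0}^2g^n_j\,(v^n)^j\Big]ds ,
\end{equation}
with
\begin{gather*}
g^n_2=-3\lambda_nZ^n,\qquad g^n_1=\mf m_n-3\lambda_nH_2(Z^n,\mf c_n),\\
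g^n_0=\mf m_nZ^n-\lambda_nH_3(Z^n,\mf c_n)+\mtt r .
\end{gather*}
We set $\mtt r=0$ after $\mf t$. By Proposition \ref{pno}, the $g^n_j$ converge in law in $L^p(0,T;\mc C^{-\alpha})$ to the coefficients of \eqref{veq}.

\begin{proposition}\label{pcd}
Under hypothesis {\rm(a)} alone, $P(\mf t>T)\to1$. Moreover, for each $t>0$, the sequence $e^{\Delta/n}X^n_t$ is tight in $\mc C^{-\alpha}$.
\end{proposition}

\begin{proof}
Before $\mf t$ we have $\|v^n\|_\infty\lesssim K\mf v$. The bracket in \eqref{vn} and the $g^n_j$ are $\lesssim(K\mf v)^3$. Put $t_1=(K\mf v)^{-3}$, which is much larger than $\eps$. For $t\le t_1$, \eqref{init} and \eqref{vn} give $\|v^n_t\|_\infty\lesssim n^\beta\mf v$. They also give $\|v^n_\eps\|_\infty\lesssim n^\beta$.

For $t\ge\eps$, \eqref{vn} gives $\|\nabla v^n_t\|_\infty\lesssim\eps^{-1/2}K\mf v$. So we may move the powers of $v^n$ outside $e^{\rho^2\Delta}$, with an error $\lesssim\rho\,\eps^{-1/2}(K\mf v)^6$, which tends to $0$. On $[\eps,\mf t\wedge T)$, the function $v^n$ therefore solves equation \eqref{pde} of the appendix. Its coefficients are $e^{\rho^2\Delta}g^n_j$, plus this error for $j=0$. The corresponding quantity $\Xi$ is bounded in probability.

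By Lemma \ref{lap}, for $t_1\le t<\mf t\wedge T$,
\[
\|v^n_t\|_\infty\lesssim t_1^{-7/25}(\Xi^2+n^\beta)^5=(K\mf v)^{21/25}(\Xi^2+n^\beta)^5 .
\]
Choose $\beta$ small. With probability tending to one, $\|Y_t\|_\infty=o(K\mf v)$ for all $t<\mf t\wedge T$. By \eqref{Ym}, $\|m\|_\infty\le K/(2\ell)$ at these times. One jump changes $m$ by $O(\ell^{-2})$, and $\mf t>0$ by \eqref{init}. Hence $\mf t>T$.

Now fix $t>0$ and take $T>t$. Lemma \ref{lap} on $[t/2,t]$ shows that $\|v^n_t\|_\infty$ is bounded in probability. By Proposition \ref{pno}, $Y_t$ is bounded in probability in $\mc C^{-\alpha/2}$. The same is true of $e^{\Delta/n}X^n_t=e^{(\eps^2-\rho^2)\Delta}Y_t$. This space embeds compactly in $\mc C^{-\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By \eqref{init},
\[
\|Y_0-e^{\Delta/n}X^n_0\|_{\mc C^{-\alpha}}\lesssim\eps^\alpha\|Y_0\|_\infty\longrightarrow0 .
\]
So $Y_0$ converges in law to $X_0$. By Proposition \ref{pno} and Skorohod's representation, we may assume that $Y_0$, $Z^n$ and the $g^n_j$ converge almost surely, and that $X_0$ is independent of the noise. By Proposition \ref{pcd}, \eqref{vn} holds on $[0,T]$ with probability tending to one.

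Let $v$ be the solution of \eqref{veq}, and put $d_n(t)=\|v^n_t-v_t\|_{\mc C^{3\alpha}}$. We use the estimates
\begin{gather*}
\|gw\|_{\mc C^{-\alpha}}\lesssim\|g\|_{\mc C^{-\alpha}}\|w\|_{\mc C^{3\alpha}},\qquad
\|e^{t\Delta}g\|_{\mc C^{3\alpha}}\lesssim t^{-2\alpha}\|g\|_{\mc C^{-\alpha}},\\
\|(e^{\rho^2\Delta}-1)g\|_{\mc C^{-2\alpha}}\lesssim\rho^\alpha\|g\|_{\mc C^{-\alpha}} .
\end{gather*}
As long as $s^{2\alpha}d_n(s)\le1$ for all $s\le t$, they give
\[
d_n(t)\le o(1)\,t^{-2\alpha}+\int_0^t(t-s)^{-2\alpha}s^{-4\alpha}\,h(s)\,d_n(s)\,ds ,
\]
where $h\in L^p(0,T)$ depends only on $v$ and on the limit coefficients. By H\"older's and Gronwall's inequalities, $\sup_tt^{2\alpha}d_n(t)\to0$. Inserting this in \eqref{vn}, we find that $v^n\to v$ uniformly in $\mc C^{-\alpha}$. Hence $Y=Z^n+v^n+\mtt e$ converges to $Z+v$ in $D([0,T],\mc H_{-3})$. By \eqref{XY}, so does $X^n$.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{sp2}

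We return to microscopic time, and to the general scales $\ell$ of Section \ref{ssk}.

\begin{lemma}\label{l6}
Assume that $\mtt p<0$ on $(0,1]$. For any initial laws and any $t>0$, the laws of $\sigma(n^2t)$ satisfy hypothesis {\rm(a)}.
\end{lemma}

\begin{proof}
Fix small $\theta$ and $\kappa$, and a horizon $T>t$. For a level $h\in\{1,1/2,1/4,\dots\}$, let $\ell=K/h$. We consider the levels for which $\ell\le\eps^{\theta-1}$. Let $\mc E(h,s_0)$ be the event that $\|P_{\ell^2}\sigma(s)\|_\infty\le h$ for all $s_0\le s\le Tn^2$. The event $\mc E(1,0)$ always holds.

We claim that there is a constant $C_0$ such that, outside an event of probability $O(n^{-M})$ uniformly in $h$,
\begin{equation}\label{desc}
\mc E(h,s_0)\quad\text{implies}\quad\mc E\big(h/2,\ s_0+C_0\eps^{-2}h^{-2}\big).
\end{equation}

Restart the process at time $s_0$, and let $s_1=s_0+r\log n$. On $\mc E(h,s_0)$ the stopping time $\mf t$ is not reached. Apply \eqref{duh} with the lattice kernel, Theorem \ref{tbg}, \eqref{path} and Lemma \ref{l5}(b). For $s\ge s_1$ we obtain
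\[
m(s)=P_{s-s_1}m(s_1)+\eps^2\int_{s_1}^sP_{s-u+r}\big[\mtt p(m(u))+\mtt r_u\big]du+\mtt e_s ,
\]
with
\[
|\mtt r|\lle K^2\ell^{-3}+\eps^2h+K^C(\eps^2\ell^{-2}+\eps^4\ell),\qquad |\mtt e|\lle\ell^{-1}+\eps^2K^C .
\]
Since $h=K/\ell$ and $\eps\ell\le\eps^\theta$, this gives $|\mtt r|\lle h^3/K$ and $|\mtt e|\lle h/K$.

The operator $P_{u+r}-P_u$ has norm $\lesssim\min\{1,r/u\}$ on $\ell^\infty$. So dropping the shift $r$ in the integral adds to $\mtt e$ a term $\lle\eps^2rh^3\lesssim h/K$. Moreover, $|\mtt p'|\lesssim h^2$ on $[-2h,2h]$. Thus $w=m-\mtt e$ solves
\[
\partial_sw=\Delta w+\eps^2\big(\mtt p(w)+\mtt r'\big),\qquad |\mtt r'|\lle h^3/K .
\]
By hypothesis, and since $\lambda>0$, there is $c_0>0$ such that $\mtt p(w)\le-c_0w^3$ on $[0,1+c_0]$. By the maximum principle, $\|w\|_\infty$ decreases at a rate at least of order $\eps^2h^3$ as long as it exceeds $h/3$. After a time $O(\eps^{-2}h^{-2})$ it is at most $h/3$, and it remains so. Then $\|m\|_\infty\le h/2$. Since $P_{4r}\sigma=P_{3r}m$ and $r\log n\le\eps^{-2}h^{-2}$, the claim \eqref{desc} follows.

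We iterate \eqref{desc} over the $O(\log n)$ levels, until $\eps^{\theta-1}/2<\ell\le\eps^{\theta-1}$. The total time used is $\lesssim\eps^{-4+2\theta}=o(n^2)$. Theorem \ref{tle} at the last level then gives
\[
\|W(\sigma(n^2t))\|_{L^p}\lle K^k\|W\|_2
\]
for all $W$ of degree at most $k$ supported in a square of side $\ell$. The exceptional event contributes at most $O(n^{-M/p})\|W\|_1$, which is negligible for $M$ large. Since $\theta$ and $\kappa$ are arbitrarily small, hypothesis (a) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The first assertion follows from Lemma \ref{l6} at time $t/2$, the Markov property and Proposition \ref{pcd}.

The chain is irreducible for large $n$. Let $\mu_n$ be its stationary state. By Lemma \ref{l6}, $\mu_n$ satisfies (a). By the first assertion, every subsequence has a further subsequence along which (b) holds. Along it, Theorem \ref{t1} shows that $X^n$ converges to a solution $X$ of \eqref{spde}. This process is continuous, and it is stationary because $X^n$ is. So the law of $X_0$ is invariant for \eqref{spde}, and it is therefore the $\Phi^4_2$ measure. The limit does not depend on the subsequence, which completes the proof.
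\end{proof}

\appendix

\section{An a priori estimate}

\begin{lemma}\label{lap}
Let $v$, smooth in space and Lipschitz in time, solve
\begin{equation}\label{pde}
\partial_tv=\Delta v-\lambda'v^3+g_2v^2+g_1v+g_0
\end{equation}
on $[0,T']\times\bb T^2$, where $T'\le T$ and $\lambda/2\le\lambda'\le2\lambda$. Let $\Xi=1+\sum_j\|g_j\|_{L^p(0,T';\mc C^{-\alpha})}$, with $p=400$. Then, for $0\le s<t\le T'$,
\[
\|v_t\|_{L^4}\lesssim\Xi^2+\min\{\|v_0\|_{L^4},t^{-1/2}\},\qquad
\|v_t\|_\infty\lesssim(t-s)^{-7/25}\Big(\Xi+\sup_{[s,t]}\|v\|_{L^4}\Big)^5 .
\]
\end{lemma}

\begin{proof}
Multiply the equation by $v^3$ and integrate. Put $\mc E=1+\int(v^2|\nabla v|^2+v^6)$. For $j\le2$ and $w=v^{j+3}$, we have $\|w\|_{L^1}\lesssim\mc E^{5/6}$ and $\|\nabla w\|_{L^1}\lesssim\mc E$. By duality and interpolation,
\[
|\langle g_j,w\rangle|\lesssim\|g_j\|_{\mc C^{-\alpha}}\|w\|_{L^1}^{6/7}\|w\|_{W^{1,1}}^{1/7}\lesssim\|g_j\|_{\mc C^{-\alpha}}\,\mc E^{6/7}.
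\]
By Young's inequality, $y=\|v\|_{L^4}^4$ satisfies $y'\le-c_1y^{3/2}+\phi$, where $c_1>0$, $\phi\ge0$ and $\int\phi\lesssim\Xi^7$. The function $\tilde y=y-\int_0^t\phi$ satisfies $\tilde y'\le-c_1\tilde y_+^{3/2}$. The first bound follows.

For the second, let
\[
b=\Xi+\sup_{[s,t]}\|v\|_{L^4},\qquad N=\sup_{s<u\le t}(u-s)^{7/25}\|v_u\|_{\mc C^{3\alpha}} .
\]
We estimate the terms of Duhamel's formula, started at time $s$.

The initial value lies in $L^4\subset B^{-1/2}_{\infty,\infty}$, and $(1/2+3\alpha)/2=7/25$. So it contributes $\lesssim b$ to $N$. The cubic term lies in $L^{4/3}\subset B^{-3/2}_{\infty,\infty}$ and contributes $\lesssim b^3$.

For the other terms, the characterization of Besov norms by differences gives
\[
\|v^j\|_{B^{3\alpha/2}_{2,\infty}}\lesssim b^{3/2}\|v\|_{\mc C^{3\alpha}}^{1/2},\qquad j=1,2 .
\]
So $g_jv^j$ is bounded in $B^{-\alpha}_{2,\infty}\subset B^{-1-\alpha}_{\infty,\infty}$ by a constant times $\|g_j\|_{\mc C^{-\alpha}}\,b^{3/2}\|v\|_{\mc C^{3\alpha}}^{1/2}$. The time singularities are integrable, since $(1+4\alpha)/2+7/50+1/p<1$. The term $g_0$ contributes $\lesssim b$.

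Altogether $N\lesssim b^3+b^{5/2}N^{1/2}$. Since $N$ is finite, $N\lesssim b^5$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BG} L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, Comm. Math. Phys. 183 (1997).

\bibitem{BPRS} L. Bertini, E. Presutti, B. R\"udiger, E. Saada, Dynamical fluctuations at the critical point: convergence to a nonlinear stochastic PDE, Theory Probab. Appl. 38 (1993).

\bibitem{BBL} J. Borcea, P. Br\"and\'en, T. M. Liggett, Negative dependence and the geometry of polynomials, J. Amer. Math. Soc. 22 (2009).

\bibitem{BR} T. Brox, H. Rost, Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities, Ann. Probab. 12 (1984).

\bibitem{CLT} L. Cardoso, C. Landim, K. Tsunoda, Critical stationary fluctuations in reaction--diffusion processes, arXiv:2603.09039.

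\bibitem{CY} C.-C. Chang, H.-T. Yau, Fluctuations of one dimensional Ginzburg--Landau models in nonequilibrium, Comm. Math. Phys. 145 (1992).

\bibitem{DL} B. Dagallier, C. Landim, Critical dynamical fluctuations in reaction-diffusion processes, preprint, 2025.

\bibitem{DD} G. Da Prato, A. Debussche, Strong solutions to the stochastic quantization equations, Ann. Probab. 31 (2003).

\bibitem{DFL} A. De Masi, P. A. Ferrari, J. L. Lebowitz, Reaction-diffusion equations for interacting particle systems, J. Stat. Phys. 44 (1986).

\bibitem{DP} A. De Masi, E. Presutti, \emph{Mathematical Methods for Hydrodynamic Limits}, Lecture Notes in Math. 1501, Springer, 1991.

\bibitem{FR} J. Fritz, B. R\"udiger, Time dependent critical fluctuations of a one dimensional local mean field model, Probab. Theory Related Fields 103 (1995).

\bibitem{GJ} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, Arch. Ration. Mech. Anal. 212 (2014).

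\bibitem{GMW} P. Grazieschi, K. Matetski, H. Weber, The dynamical Ising--Kac model in 3D converges to $\Phi^4_3$, Probab. Theory Related Fields 191 (2025).

\bibitem{JS} J. Jacod, A. N. Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem{JL} M. Jara, C. Landim, The stochastic heat equation as the limit of a stirring dynamics perturbed by a voter model, Ann. Appl. Probab. 33 (2023).

\bibitem{JM} M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{LS} C. Landim, S. Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.

\bibitem{MW1} J.-C. Mourrat, H. Weber, Convergence of the two-dimensional dynamic Ising--Kac model to $\Phi^4_2$, Comm. Pure Appl. Math. 70 (2017).

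\bibitem{MW2} J.-C. Mourrat, H. Weber, Global well-posedness of the dynamic $\Phi^4$ model in the plane, Ann. Probab. 45 (2017).

\bibitem{RZZ} M. R\"ockner, R. Zhu, X. Zhu, Ergodicity for the stochastic quantization problems on the 2D-torus, Comm. Math. Phys. 352 (2017).

\bibitem{TW} P. Tsatsoulis, H. Weber, Spectral gap for the stochastic quantization equation on the 2-dimensional torus, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).

\bibitem{Z} Q. Zhang, Stochastic Cahn--Hilliard equation and $\phi^4_1$ Gibbs measure from one-dimensional Ising--Kac--Kawasaki dynamics, arXiv:2603.29923.

\end{thebibliography}

\end{document}
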